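\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,bm}
\usepackage[hidelinks]{hyperref}

\title{Sharp bounds on tensor ranks of permanents, monomials,\\ and cross oddtowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand*{\eqdef}{\stackrel{\mbox{\normalfont\tiny def}}{=}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\va}{{\bm{a}}}
\newcommand*{\valpha}{{\bm{\alpha}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\maketitle

\begin{abstract}
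The tensor rank of the $n\times n$ permanent is the least number of terms needed to write it as a sum of products of linear forms, one form in each row. We prove that this rank is $2^{n-1}$ over every field of characteristic other than $2$, so that Glynn's formula is optimal. More generally, we show that the tensor rank of every complex monomial equals its Waring rank, and we find the rank of every tensor product of $W$-states. The proofs iterate a splitting step that resembles one in the work of Dong, Ouyang, and Wei on $k$-wise oddtowns.

We also find the sharp asymptotics of the oddtown problem for $k$ different families. It follows that a conjecture of O'Neill and Verstra\"ete fails for almost all values of its parameters.
\end{abstract}

\section{Introduction} \label{sec:intro}

Many extremal problems about intersections are questions about rank. Write $[n]\eqdef\{1,\dots,n\}$. A classical example is the two-family version of the oddtown theorem~\cite{BF}:

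\begin{center}
\begin{minipage}{0.9\textwidth}
\emph{Let $F_1,\dots,F_m$ and $G_1,\dots,G_m$ be subsets of $[n]$. If $|F_i\cap G_j|$ is odd exactly when $i=j$, then $m\le n$.}
\end{minipage}
\end{center}

\noindent This says that the identity matrix has full rank over $\F_2$. With $k$ families, matrices give way to tensors. A \emph{tensor of order $k$} over a field $\F$ is a multilinear form $T$ on a product $E_1\times\dots\times E_k$ of finite-dimensional spaces. Its \emph{rank} $\rk T$ is the least $N$ for which there are linear forms $\lambda_{ij}$ with
\begin{equation} \label{eq:decomposition}
T(v_1,\dots,v_k)=\sum_{j=1}^N\lambda_{1j}(v_1)\cdots\lambda_{kj}(v_k).
\end{equation}
Dividing the arguments into two groups turns $T$ into a matrix, called a \emph{flattening}, whose rank is at most $\rk T$.

When $T$ is symmetric, one may require $\lambda_{1j},\dots,\lambda_{kj}$ to be proportional for each $j$. This defines the \emph{Waring rank}, and over $\F_2$ it amounts to taking the $k$ families equal. Comon's conjecture~\cite{CGLM} asserts that the two ranks agree over $\CC$. It is false in general; see~\cite{Shitov,Li}. Thus the exact results on Waring rank obtained by commutative algebra~\cite{RS,CCG,Lee,CCCGW} do not by themselves determine any tensor rank.

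In this paper, we carry those results over to tensor rank. Our starting point is the recent work of Dong, Ouyang, and Wei~\cite{DOW} on single families with prescribed $k$-wise intersection parities. To gain a factor of $2$ over the flattening bound, they split the ground set into one member of the family and its complement, and apply a rank bound on each side. We show that this factor survives when the families are different, by a similar step that can be repeated once for each argument of the tensor.

\paragraph{The permanent problem.} The permanent of an $n\times n$ matrix is a symmetric multilinear form $\per_n$ in the rows. Ryser's formula~\cite{Ryser} shows that $\rk\per_n\le 2^n-1$. In characteristic other than $2$, Glynn's formula~\cite{Glynn}
\[
\per_n(X)=\frac1{2^{n-1}}\sum_{\delta\in\{\pm1\}^n,\ \delta_1=1}\delta_1\cdots\delta_n\prod_{i=1}^n\bigl(\delta_1x_{i1}+\dots+\delta_nx_{in}\bigr)
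\]
improves this to $2^{n-1}$. Flattenings give the lower bound $\binom n{\lfloor n/2\rfloor}$, which is smaller by a factor of order $\sqrt n$; see Derksen~\cite{Derksen}. Glynn's formula is optimal for $n=3$, see Ilten and Teitler~\cite{IT}, and for $n=4$, by a theorem of Han, Ju, and Kim~\cite{HJK}. We know of no exact value for larger $n$.

The permanent belongs to a larger family. Let $\va=(a_1,\dots,a_n)$ be a vector of integers with $1\le a_1\le\dots\le a_n$, and let $k=a_1+\dots+a_n$. Denote by $y_1,\dots,y_n$ the standard basis of $\F^n$. The \emph{monomial tensor} $M_\va$ takes the value $1$ at $(y_{i_1},\dots,y_{i_k})$ if each $i\in[n]$ occurs exactly $a_i$ times among the indices, and the value $0$ otherwise. For instance, $\per_n=M_{(1,\dots,1)}$, and $W_d\eqdef M_{(1,d-1)}$ is the \emph{$W$-state} of order $d$. Carlini, Catalisano, and Geramita~\cite{CCG} proved that the complex Waring rank of $M_\va$ is
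\[
r(\va)\eqdef(a_2+1)\cdots(a_n+1).
\]
Chen, Chitambar, Duan, Ji, and Winter~\cite{CCDJW} found the tensor rank when $n=2$, and Gesmundo, Oneto, and Ventura~\cite{GOV} treated certain partially symmetric ranks. This leaves the following problem.

\begin{problem} \label{prob:main}
Determine the tensor rank of $\per_n$ for every $n$, and of $M_\va$ for every $\va$.
\end{problem}

Our main result solves Problem~\ref{prob:main} over $\CC$, and for the permanent in every characteristic except $2$.

\begin{theorem} \label{thm:main}
Over every field, $\rk M_\va\ge r(\va)$. Equality holds if the field contains a primitive $(a_i+1)$-th root of unity for each $i\ge2$. In particular, over every field of characteristic other than $2$,
\[
\rk\per_n=2^{n-1}.
\]
\end{theorem}

The lower bound is a case of a general one. A symmetric tensor $T\ne0$ on $E^k$ is the same thing as a linear form on the degree-$k$ part $\Sym^kE$ of the polynomial ring $\Sym E$. Its \emph{apolar algebra} is the graded quotient $A=A_0\oplus\dots\oplus A_k$ of $\Sym E$ given by
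\[
A_s\eqdef\Sym^sE\big/\bigl\{f:T(fw)=0\text{ for all }w\in\Sym^{k-s}E\bigr\}.
\]
Thus $\dim A_s$ is the rank of a flattening. For $J\subseteq A$, let $\Ann J\eqdef\{f\in A:fJ=0\}$.

\begin{theorem} \label{thm:general}
Let $T\ne0$ be a symmetric tensor of order $k$ over an infinite field, and let $J$ be a subspace of $A_e$, where $1\le e\le k$. Then there is $\theta\in J$ such that the graded algebra $Q\eqdef A/(\Ann J+\theta A)$ satisfies
\[
\rk T\ge\dim A_r+\sum_{j\ge1}\dim Q_{r+je}\qquad\text{for every }0\le r\le k.
\]
In particular, $\rk T\ge\frac1e\dim Q$.
\end{theorem}

For Waring rank, the bound $\frac1e\dim Q$ with a general $\theta\in J$ is due to Carlini, Catalisano, Chiantini, Geramita, and Woo~\cite{CCCGW}; see~\cite{RS,CCG,DT} for earlier and related bounds. They call a form \emph{$e$-computable} if its Waring rank attains this bound for some $J$. A general $\theta$ minimizes $\dim Q$, so Theorem~\ref{thm:general} proves Comon's conjecture for every $e$-computable form.

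The method gives further exact values. For $k\le m$, let $\per_{k,m}$ be the permanent of a $k\times m$ matrix, whose value at $(y_{i_1},\dots,y_{i_k})$ is $1$ if the indices are distinct and $0$ otherwise.

\begin{theorem} \label{thm:more}
The following hold over $\CC$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item If $M_{\va_1},\dots,M_{\va_p}$ have the same order $k\ge2$, then their sum in disjoint sets of variables has rank $r(\va_1)+\dots+r(\va_p)$.
\item If $k=2t+1\le m$, then $\rk\per_{k,m}=\binom m0+\binom m1+\dots+\binom mt$.
\item If $d_1,\dots,d_n\ge2$, then the tensor $W_{d_1}\otimes\dots\otimes W_{d_n}$ of order $d_1+\dots+d_n$ has rank $2^{n-1}(d_1+\dots+d_n-2n+2)$.
\end{enumerate}
\end{theorem}

Products of $W$-states are the examples by which Christandl, Jensen, and Zuiddam~\cite{CJZ} showed that rank is not multiplicative. Chen and Friedland~\cite{CF} proved that $\rk(W_3\otimes W_3)=8$. The upper bound in (c) is due to Ballico, Bernardi, Christandl, and Gesmundo~\cite{BBCG} when all $d_i=3$, and to Canino, Casarotti, and Santarsiero~\cite{CCS} in general. Our contribution to Theorems~\ref{thm:main} and~\ref{thm:more} is the lower bounds. The table compares some small cases with the flattening bound.

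\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
tensor & $\per_5$ & $\per_6$ & $M_{(1,1,2)}$ & $M_{(2,2,2)}$ & $\per_{5,6}$ & $W_3\otimes W_3\otimes W_3$\\
\hline
flattening bound & 10 & 20 & 4 & 7 & 15 & 8\\
\hline
rank over $\CC$ & 16 & 32 & 6 & 9 & 22 & 20\\
\hline
\end{tabular}
\end{center}

\paragraph{The cross oddtown problem.} We now return to set families. For $2\le t\le k$, let $b_{k,t}(n)$ be the largest $m$ for which there are sets $F_{j,i}\subseteq[n]$, with $j\in[k]$ and $i\in[m]$, such that
\[
|F_{1,i_1}\cap\dots\cap F_{k,i_k}|\text{ is even}\iff|\{i_1,\dots,i_k\}|\ge t.
\]
O'Neill and Verstra\"ete~\cite{OV} proved that $b_{k,t}(n)=\Theta(n^{1/(t-1)})$ when $2t-2\le k$, and that $b_{k,k}(n)=\Theta(n^{1/\lfloor k/2\rfloor})$. They conjectured that
\begin{equation} \label{eq:conjecture}
b_{k,t}(n)=O\bigl(n^{1/\lfloor k/2\rfloor}\bigr)\qquad\text{whenever }2t-2>k.
\end{equation}
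We determine $b_{k,t}(n)$ up to an additive constant. As usual, $\binom si=0$ unless $0\le i\le s$.

\begin{theorem} \label{thm:cross}
Fix $2\le t\le k$. Let $s$ be the least positive integer such that $\binom si$ is even for every integer $i$ with $2s+2-t\le i\le k-t$. Let $g=2$ if $2s<k$ and $\binom s{t-1-s}\binom{s-1}{k-t}$ is odd, and let $g=1$ otherwise. Then, as $n\to\infty$,
\[
b_{k,t}(n)=(s!\,n/g)^{1/s}+O(1).
\]
\end{theorem}

\begin{corollary} \label{coro:conjecture}
Let $4\le k<2t-2$ and $t\le k$, and put $q=\lfloor k/2\rfloor-1$. For even $k$, the bound \eqref{eq:conjecture} holds if and only if $\binom q{k-t}$ is odd. For odd $k$, it holds if and only if $\binom q{k-t}$ or $\binom q{k-t-1}$ is odd. Hence it holds for only $O(K^{\log_23})$ of the $\Theta(K^2)$ such pairs with $k\le K$.
\end{corollary}

The first failure is $b_{6,5}(n)=\sqrt n+O(1)$. The families that refute \eqref{eq:conjecture} are the canonical constructions of~\cite{DOW}. What we add is the computation of $s$ and $g$, and the proof that $k$ different families do no better than one.

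\paragraph{Paper organization.} Section~\ref{sec:prelim} contains the Splitting Lemma, our main tool. Section~\ref{sec:upper} gives the decompositions behind Theorems~\ref{thm:main} and~\ref{thm:more}. In Section~\ref{sec:lower} we prove Theorem~\ref{thm:general} and the matching lower bounds. Section~\ref{sec:cross} treats cross oddtowns, and Section~\ref{sec:remark} lists open problems.

\section{Preliminaries} \label{sec:prelim}

Extending the field cannot increase the rank, so for lower bounds we may assume that $\F$ is infinite. In this section $T\ne0$ is any tensor over such a field. Fix a decomposition \eqref{eq:decomposition} with $N=\rk T$, so that every $\lambda_{ij}$ is nonzero. The index set $[N]$ plays the role of the ground set.

For $S\subseteq[k]$, let $E_S\eqdef\bigotimes_{i\in S}E_i$, with $E_\varnothing=\F$. Define the linear map
\[
\ev\colon E_S\to\F^N,\qquad\bigotimes_{i\in S}v_i\mapsto\Bigl(\prod_{i\in S}\lambda_{ij}(v_i)\Bigr)_{j\in[N]},
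\]
and let $h(S)\eqdef\dim\ev(E_S)\le N$. If $S$ and $B$ are disjoint, $f\in E_S$, and $\tau\in E_B$, then $\ev(f\otimes\tau)$ is the coordinatewise product $\ev(f)\cdot\ev(\tau)$. The kernel of the flattening at $S$ is
\[
Z_S\eqdef\bigl\{f\in E_S:T(f\otimes w)=0\text{ for all }w\in E_{[k]\setminus S}\bigr\}.
\]
By \eqref{eq:decomposition}, $T(f\otimes w)$ is the sum of the coordinates of $\ev(f)\cdot\ev(w)$. Therefore
\begin{equation} \label{eq:kernel}
\ev(f)=0\implies f\in Z_S,\qquad\text{and so}\qquad h(S)\ge\codim Z_S.
\end{equation}

Let $J$ be a subspace of $E_B$. Call $\tau\in J$ \emph{full} if the support of $\ev(\tau)$ contains the support of $\ev(\tau')$ for every $\tau'\in J$. The elements that are not full lie in finitely many proper subspaces of $J$, so a full element exists.

\begin{lemma}[Splitting Lemma] \label{lem:split}
Let $S,B\subseteq[k]$ be disjoint, let $J$ be a subspace of $E_B$, and let $\tau\in J$ be full. Put $Z_S(J)\eqdef\{f\in E_S:f\otimes J\subseteq Z_{S\cup B}\}$. Then
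\[
h(S\cup B)\ge h(S)+\codim\bigl(Z_{S\cup B}+Z_S(J)\otimes E_B+E_S\otimes\tau\bigr),
\]
where the codimension is taken in $E_{S\cup B}$.
\end{lemma}

\begin{proof}
Let $Y\subseteq[N]$ be the support of $\ev(\tau)$, and write
\[
U\eqdef Z_S(J)\otimes E_B+E_S\otimes\tau,\qquad C\eqdef\ev(E_S),\qquad C_0\eqdef\{c\in C:c\text{ vanishes on }Y\}.
\]
We find a subspace of $\ev(U)$ on each side of the partition $[N]=Y\cup([N]\setminus Y)$.
\begin{itemize}
\item The space $\ev(E_S\otimes\tau)=C\cdot\ev(\tau)$ is supported on $Y$. Multiplication by $\ev(\tau)$ has kernel $C_0$ on $C$, so this space has dimension $h(S)-\dim C_0$.
\item Suppose that $\ev(f)\in C_0$. Since $\tau$ is full, $\ev(f\otimes\tau')=0$ for every $\tau'\in J$, and so $f\in Z_S(J)$ by \eqref{eq:kernel}. As the $\lambda_{ij}$ are nonzero and $\F$ is infinite, there is $\ell\in E_B$ such that $\ev(\ell)$ has no zero coordinate. Then $\ev(U)$ contains $C_0\cdot\ev(\ell)$, which is supported on $[N]\setminus Y$ and has dimension $\dim C_0$.
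\end{itemize}
The supports are disjoint, so the dimensions add up to give $\dim\ev(U)\ge h(S)$. Finally, by \eqref{eq:kernel},
\[
h(S\cup B)-\dim\ev(U)=\codim(U+\ker\ev)\ge\codim(U+Z_{S\cup B}).\qedhere
\]
\end{proof}

The lemma uses one earlier idea and resembles another.
\begin{itemize}
\item Letting a space of functions on $[N]$ grow by multiplication with a nowhere vanishing function is the method of~\cite{RS,CCG,CCCGW}. In~\cite{CCG,CCCGW} the terms outside $Y$ are discarded at the start. Without symmetry this is not possible, because $Y$ changes with $B$ and every term may be discarded at some step.
\item Counting on both $Y$ and its complement resembles the step used in~\cite[Section 4, Case 2]{DOW}. Here it recovers exactly the dimensions that multiplication by $\ev(\tau)$ destroys, so the sets $Y$ of different steps need not be related.
\end{itemize}

\section{The upper bounds in Theorems~\ref{thm:main} and~\ref{thm:more}} \label{sec:upper}

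The bounds in this section are known. We include short proofs of two of them. The first decomposition is the one in~\cite{BBT}, and for the permanent it is Glynn's formula.

\begin{proposition} \label{prop:monomial}
If $\F$ contains a primitive $(a_i+1)$-th root of unity for each $i\ge2$, then $\rk M_\va\le r(\va)$.
\end{proposition}

\begin{proof}
The hypothesis implies that $r(\va)\ne0$ in $\F$. Let $\zeta=(\zeta_2,\dots,\zeta_n)$ range over the $r(\va)$ tuples with $\zeta_i^{a_i+1}=1$ for all $i$. Define $\lambda_\zeta$ by $\lambda_\zeta(y_1)=1$ and $\lambda_\zeta(y_i)=\zeta_i$ for $i\ge2$, and consider
\[
\frac1{r(\va)}\sum_\zeta\zeta_2\cdots\zeta_n\cdot\lambda_\zeta^{\otimes k}.
\]
At a $k$-tuple in which $y_i$ occurs $b_i$ times, this tensor equals $1$ if $b_i\equiv a_i\pmod{a_i+1}$ for all $i\ge2$, and $0$ otherwise. The congruences give $b_i\ge a_i$ for $i\ge2$. If one of these inequalities were strict, then $b_1\le a_1-(a_i+1)<0$. Hence the tensor is $M_\va$.
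\end{proof}

Adding such decompositions gives the upper bound in Theorem~\ref{thm:more}(a). The upper bound in (b) follows from the theorem of Lee~\cite{Lee} that the elementary symmetric polynomial of degree $2t+1$ in $m\ge2t+1$ variables has complex Waring rank $\sum_{i\le t}\binom mi$. It remains to treat (c).

\begin{proposition}[\cite{BBCG,CCS}] \label{prop:W}
Let $D=\sum_{i=1}^n(d_i-2)$. Then $\rk(W_{d_1}\otimes\dots\otimes W_{d_n})\le2^{n-1}(D+2)$ over $\CC$.
\end{proposition}

\begin{proof}
Let $\eta,\xi$ be the basis dual to $y_1,y_2$, so that $W_d$ is the coefficient of $z^{d-1}$ in $(z\xi+\eta)^{\otimes d}$. Choose distinct numbers $c_1,\dots,c_{d-2}$ with sum $0$, and define tensor-valued polynomials $H$ and $G$ by
\[
H(z)\eqdef\prod_{l=1}^{d-2}(z-c_l)\cdot(z\xi+\eta)^{\otimes d},\qquad G(z^2)\eqdef\frac{H(z)-H(-z)}{2z}.
\]
Then $G$ has degree $d-2$ and leading coefficient $W_d$. Let $\nu(x)$ count the indices $l$ with $c_l^2=x$. For $x\ne0$ the definition gives $\rk G(x)\le2-\nu(x)$. The same holds for $x=0$ if $\nu(0)=1$, because $G(0)=H'(0)$ is then a multiple of $\eta^{\otimes d}$.

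Construct $G_i$ and $\nu_i$ in this way for each $d_i$. Choose shifts $\sigma_i$ such that the sets $\{\sigma_i\}\cup\{x:\nu_i(x-\sigma_i)>0\}$ are pairwise disjoint. Let $\Omega$ be a set of $D+1$ numbers, consisting of every $x$ with $\nu_i(x-\sigma_i)>0$ for some $i$, and of further numbers different from all the $\sigma_i$. The polynomial $\bigotimes_iG_i(x-\sigma_i)$ has degree $D$. By interpolation, its leading coefficient $\bigotimes_iW_{d_i}$ is a linear combination of its values on $\Omega$, and so has rank at most
\[
\sum_{x\in\Omega}\Bigl(2^n-2^{n-1}\sum_{i=1}^n\nu_i(x-\sigma_i)\Bigr)=2^n(D+1)-2^{n-1}D=2^{n-1}(D+2).\qedhere
\]
\end{proof}

\section{The lower bounds in Theorems~\ref{thm:main} and~\ref{thm:more}} \label{sec:lower}

We first iterate the Splitting Lemma for a symmetric tensor.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $|S|=s$, multiplication gives a surjection $\pi\colon E_S=E^{\otimes s}\to A_s$. Its kernel is $Z_S$, and $\pi(f\otimes f')=\pi(f)\pi(f')$. Let $\widetilde J\eqdef\pi^{-1}(J)\subseteq E^{\otimes e}$. For each interval $B\subseteq[k]$ of length $e$, we regard $\widetilde J$ as a subspace of $E_B$. Since $\F$ is infinite, some $\tau\in\widetilde J$ is full for all these intervals at once. Put $\theta\eqdef\pi(\tau)$.

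Suppose that $s+e\le k$, and take $S=[s]$ and $B=[s+e]\setminus[s]$. Then $\pi$ maps $Z_S(\widetilde J)$ into $\Ann J$, which is an ideal. Consequently
\[
\pi\bigl(Z_{S\cup B}+Z_S(\widetilde J)\otimes E_B+E_S\otimes\tau\bigr)\subseteq(\Ann J+\theta A)_{s+e},
\]
and Lemma~\ref{lem:split} gives
\[
h([s+e])\ge h([s])+\dim Q_{s+e}.
\]
We have $h([r])\ge\dim A_r$ by \eqref{eq:kernel}, every value of $h$ is at most $\rk T$, and $Q$ vanishes in degrees above $k$. Summing over $s=r,r+e,\dots$ proves the first assertion. Averaging it over $r=0,\dots,e-1$, and using $\dim A_r\ge\dim Q_r$, proves the second.
\end{proof}

The following consequence avoids the element $\theta$.

\begin{corollary} \label{coro:dual}
Let $T$ be as in Theorem~\ref{thm:general}, let $J$ be a subspace of $A_1$, and put $L\eqdef JA\cap\Ann J$. Then
\[
\rk T\ge\dim A_r+\sum_{d<k-r}\dim L_d\qquad\text{for every }0\le r\le k.
\]
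\end{corollary}

\begin{proof}
By the definition of $A$, the pairing $A_s\times A_{k-s}\to\F$ given by $(f,w)\mapsto T(fw)$ is nondegenerate. An element $w\in L_{k-s}$ annihilates $\Ann J$ because $w\in JA$, and it annihilates $\theta A$ because $w\in\Ann J$. Hence $\dim Q_s\ge\dim L_{k-s}$. Now apply Theorem~\ref{thm:general} with $e=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:monomial}, only the lower bound remains, and we may assume that $\F$ is infinite. As a linear form on $\Sym^kE$, the tensor $M_\va$ extracts the coefficient of $y^\va\eqdef y_1^{a_1}\cdots y_n^{a_n}$. Hence
\[
A=\F[y_1,\dots,y_n]/(y_1^{a_1+1},\dots,y_n^{a_n+1}),
\]
and the divisors of $y^\va$ form a basis of $A$. Let $J$ be spanned by $y_1$. Then $L$ contains the $r(\va)$ divisors of $y^\va$ that are multiples of $y_1^{a_1}$. All but one of them have degree less than $k$. Corollary~\ref{coro:dual} with $r=0$ gives
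\[
\rk M_\va\ge1+\bigl(r(\va)-1\bigr)=r(\va).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}]
The upper bounds are in Section~\ref{sec:upper}. We prove the three lower bounds in turn.

\smallskip\noindent\textbf{Part (a).} Suppose that the $i$-th monomial has $n_i$ variables, and let $u_i$ be its first variable, which has the smallest exponent. The tensor $T$ extracts the sum of the coefficients of the $p$ monomials. For $1\le d\le k-1$, the degree-$d$ divisors of these monomials are linearly independent in $A_d$, as one sees by pairing them with the complementary divisors. In particular, $\dim A_1=n_1+\dots+n_p$.

Let $J$ be spanned by $u_1,\dots,u_p$. A divisor of the $i$-th monomial that contains the full power of $u_i$ lies in $JA$ and is annihilated by every $u_j$, so it lies in $L$. There are $r(\va_i)$ such divisors. One has degree $k$, and $n_i-1$ have degree $k-1$. Corollary~\ref{coro:dual} with $r=1$ gives
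\[
\rk T\ge\sum_{i=1}^pn_i+\sum_{i=1}^p\bigl(r(\va_i)-n_i\bigr)=\sum_{i=1}^pr(\va_i).
\]

\smallskip\noindent\textbf{Part (b).} Let $J$ be spanned by $y_m$. Since $y_m^2=0$ in $A$, we have $L=y_mA$. For $P\subseteq[m-1]$, write $y_P=\prod_{i\in P}y_i$. If $|P|=s$ and $|R|=2t-s$, then $\per_{k,m}(y_P\cdot y_my_R)$ is $1$ when $P\cap R=\varnothing$ and $0$ otherwise. By Gottlieb's theorem~\cite{Gottlieb}, the inclusion matrix between two layers of a Boolean lattice has full rank in characteristic $0$. Applying this to the sets $P$ and $[m-1]\setminus R$, we get $\dim L_{k-s}\ge\binom{m-1}{\min\{s,2t-s\}}$. Corollary~\ref{coro:dual} with $r=0$ gives
\[
\rk\per_{k,m}\ge\sum_{s=0}^{t}\binom{m-1}s+\sum_{s=0}^{t-1}\binom{m-1}s=\sum_{s=0}^t\binom ms.
\]

\smallskip\noindent\textbf{Part (c).} Here $T=\bigotimes_iW_{d_i}$ is not symmetric, and we use Lemma~\ref{lem:split} directly. Let $I_i$ be the set of the $d_i$ arguments that belong to the $i$-th factor. Call $S$ \emph{proper} if $1\le|S\cap I_i|\le d_i-1$ for all $i$. Each flattening of $W_d$ with two nonempty sides has rank $2$, so the flattening of $T$ at a proper set has rank $2^n$.

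Suppose that $S$ and $S\cup\{b\}$ are proper, where $b\in I_i\setminus S$. We claim that
\begin{equation} \label{eq:step}
h(S\cup\{b\})\ge h(S)+2^{n-1}.
\end{equation}
Take $B=\{b\}$, let $J$ be spanned by $\tau=y_1$, and choose $c\in I_i\setminus(S\cup B)$. Consider the linear forms
\[
f\mapsto T(f\otimes y_1\otimes w)\qquad\text{on }E_{S\cup B},
\]
where $y_1$ is placed in argument $c$ and $w$ ranges over the tensors in the remaining arguments. These forms vanish on $Z_{S\cup B}$. They vanish on $E_S\otimes\tau$, because $W_{d_i}$ is zero when two of its arguments equal $y_1$. They vanish on $Z_S(J)\otimes E_B$, because $T$ is symmetric in the arguments $b$ and $c$. Moreover, placing $y_1$ in argument $c$ turns $W_{d_i}$ into a tensor of rank one and leaves the other factors unchanged. So the forms span a space of dimension $2^{n-1}$, and Lemma~\ref{lem:split} gives \eqref{eq:step}.

Start with a set $S$ that has one element in each $I_i$, so that $h(S)\ge2^n$ by \eqref{eq:kernel}. We can add $D=\sum_i(d_i-2)$ elements one at a time while keeping the set proper. Hence $\rk T\ge2^n+2^{n-1}D$, as required.
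\end{proof}

\section{Proof of Theorem~\ref{thm:cross}} \label{sec:cross}

We treat all parity patterns at once. For $\valpha=(\alpha_1,\dots,\alpha_k)\in\F_2^k$, let $T_{\valpha,m}$ be the symmetric tensor on $(\F_2^m)^k$ whose value at $(y_{i_1},\dots,y_{i_k})$ is $\alpha_j$, where $j=|\{i_1,\dots,i_k\}|$. Sets $F_{j,i}\subseteq[n]$ correspond to linear forms $\lambda_{jp}$, with $p\in[n]$, through the rule that $p\in F_{j,i}$ if and only if $\lambda_{jp}(y_i)=1$. Hence sets with the intersection parities $T_{\valpha,m}$ exist in $[n]$ if and only if $\rk T_{\valpha,m}\le n$ over $\F_2$. All implied constants below depend only on $k$.

We recall the canonical decomposition of~\cite{DOW} in terms of generating functions. Put $z=1+x$, a unit of the ring $\F_2[x]/(x^k)$. The elements $1,z,\dots,z^{k-1}$ form a basis of this ring, and hence so do any $k$ consecutive powers of $z$. There are therefore unique $c_i\in\F_2$ with
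\begin{equation} \label{eq:canonical}
z\sum_{j=1}^k\alpha_jx^{j-1}=\sum_{i=-\lfloor(k-1)/2\rfloor}^{\lfloor k/2\rfloor}c_iz^i\qquad\text{in }\F_2[x]/(x^k).
\end{equation}
Set $c_i=0$ for all other $i$. If $\valpha$ is not constant, then its \emph{level} $s\eqdef\max\{|i|:c_i=1\}$ is positive. Its \emph{grade} $g\in\{1,2\}$ is the number of nonzero elements among $c_s$ and $c_{-s}$. Note that $k\ge2s$, and that $k\ge2s+1$ if $g=2$.

The main theorem of~\cite{DOW} gives the leading term below when the $k$ families coincide. We show that it is unchanged when they differ.

\begin{theorem} \label{thm:pattern}
If $\valpha\in\F_2^k$ has level $s\ge1$ and grade $g$, then $\rk T_{\valpha,m}=g\binom ms+O(m^{s-1})$.
\end{theorem}

\begin{proof}
The rank is nondecreasing in $m$, so we may assume that $2^k$ divides $m$. For $X\subseteq[m]$, let $\lambda_X$ be the sum of the coordinates in $X$. Given $j\le k$ points of $[m]$, there are $\binom{m-j}{i-j}$ sets of size $i$ that contain all of them, and $\binom{m-j}i$ that contain none of them. Since $z^m=1$, for $i<k$ these numbers are congruent modulo $2$ to the coefficients of $x^{i-j}$ and $x^i$ in $z^{-j}$. For $i\ge1$ the first coefficient is $\binom{i-1}{j-1}$, which is the coefficient of $x^{j-1}$ in $z^{i-1}$. For $i\ge0$ the second is $\binom{i+j-1}{j-1}$, which is the coefficient of $x^{j-1}$ in $z^{-i-1}$. Thus \eqref{eq:canonical} yields the construction of~\cite[Section 3]{DOW}:
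\[
T_{\valpha,m}=\sum_{i=1}^sc_i\sum_{|X|=i}\lambda_X^{\otimes k}+\sum_{i=0}^sc_{-i}\sum_{|X|=i}\lambda_{[m]\setminus X}^{\otimes k}.
\]
This proves the upper bound. The terms with $i<s$ number $O(m^{s-1})$ and rank is subadditive. As in~\cite{DOW}, it is therefore enough to prove the lower bound for the highest level,
\[
T\eqdef c_s\sum_{|X|=s}\lambda_X^{\otimes k}+c_{-s}\sum_{|X|=s}\lambda_{[m]\setminus X}^{\otimes k}.
\]

We work over the algebraic closure $\F$ of $\F_2$. Let $E=\F^m$ and $E_0=\ker\lambda_{[m]}$, so that $\lambda_X=\lambda_{[m]\setminus X}$ on $E_0$. Extend each $\lambda_X$ multiplicatively to $\Sym E$. For an $s$-subset $P$ of $[m-1]$ and $d\ge s$, let $w_{P,d}\in\Sym^dE_0$ be a product of $d$ vectors from $\{y_i+y_m:i\in P\}$ in which each of these vectors occurs. The value $\lambda_X(w_{P,d})\in\{0,1\}$ does not depend on $d$. Define the matrix $\Gamma$, indexed by the $s$-subsets of $[m-1]$, by
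\[
\Gamma_{P,R}\eqdef\sum_{|X|=s}\lambda_X(w_{P,s})\lambda_X(w_{R,s}).
\]
The sets $X\subseteq[m-1]$ contribute the identity matrix, and each of the other $\binom{m-1}{s-1}$ sets contributes a matrix of rank at most one. So the rank $\rho$ of $\Gamma$ is $\binom ms-O(m^{s-1})$.

\smallskip\noindent\textbf{Case 1. $g=1$.} Here $T(w_{P,s}w_{R,k-s})=\Gamma_{P,R}$. A flattening of $T$ therefore has rank at least $\rho$, and $\rk T\ge\rho$.

\smallskip\noindent\textbf{Case 2. $g=2$.} Now $T$ vanishes on $\Sym^kE_0$. Since $\lambda_X(y_m)+\lambda_{[m]\setminus X}(y_m)=1$ and $k-s-1\ge s$, we have
\begin{equation} \label{eq:gram}
T(w_{P,s}\,y_m\,w_{R,k-s-1})=\Gamma_{P,R}.
\end{equation}
In particular, $\dim A_s\ge\rho$. Let $J$ be the image of $E_0$ in $A_1$, and take $\theta$ and $Q$ from Theorem~\ref{thm:general}. Consider the linear map
\[
\Phi(f)\eqdef\bigl(T(fw_{R,k-s-1})\bigr)_R\qquad\text{on }A_{s+1}.
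\]
By \eqref{eq:gram}, its rank is at least $\rho$. It vanishes on $(\Ann J)_{s+1}$, because each $w_{R,k-s-1}$ has a factor in $E_0$. It also vanishes on $\theta\cdot\Sym^sE_0$, because $T$ vanishes on $\Sym^kE_0$. As $\Sym^sE=\Sym^sE_0+y_m\Sym^{s-1}E$, the space $\Phi(\theta A_s)$ has dimension $O(m^{s-1})$. It follows that $\dim Q_{s+1}\ge\rho-O(m^{s-1})$. Theorem~\ref{thm:general} with $r=s$ and $e=1$ now gives
\[
\rk T\ge\dim A_s+\dim Q_{s+1}\ge2\binom ms-O(m^{s-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Let $\valpha$ consist of $t-1$ ones followed by $k-t+1$ zeros. Then $b_{k,t}(n)$ is the largest $m$ with $\rk T_{\valpha,m}\le n$. By Theorem~\ref{thm:pattern}, it suffices to show that $s$ and $g$ are the level and the grade of $\valpha$. The left side of \eqref{eq:canonical} equals $1+x^{t-1}$.

We claim that, for every integer $q\ge1$,
\begin{equation} \label{eq:level}
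\valpha\text{ has level at most }q\iff\binom qi\text{ is even for all }2q+2-t\le i\le k-t.
\end{equation}
If $q\ge\lfloor k/2\rfloor$, then both sides hold, the range of $i$ being empty. Otherwise, multiply \eqref{eq:canonical} by $z^q$. The level is at most $q$ exactly when $z^q(1+x^{t-1})$ lies in the span of $1,z,\dots,z^{2q}$, that is, when its coefficient of $x^j$ vanishes for all $2q<j<k$. This coefficient is $\binom q{j-t+1}$, which proves \eqref{eq:level}. Hence the level is $s$.

If $2s=k$, then $c_{-s}=0$ and the grade is $1$. If $2s<k$, then the truncation of $z^s(1+x^{t-1})$ to degrees below $k$ equals $\sum_{|i|\le s}c_iz^{i+s}$ in $\F_2[x]$. Taking the coefficient of $x^{2s}$, and then the value at $x=1$, we obtain
\[
c_s\equiv\binom s{2s+1-t}=\binom s{t-1-s},\qquad c_{-s}\equiv\sum_{i=0}^{k-t}\binom si\equiv\binom{s-1}{k-t}\pmod2.
\]
Hence the grade is $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:conjecture}]
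By Theorem~\ref{thm:cross}, the bound \eqref{eq:conjecture} fails exactly when $s\le q$. In \eqref{eq:level}, the range of $i$ is $\{k-t\}$ for even $k$ and $\{k-t-1,k-t\}$ for odd $k$. This gives the criterion. By Lucas's theorem, the first $2^a$ rows of Pascal's triangle contain $3^a$ odd entries, and each odd entry accounts for at most three pairs $(k,t)$.
\end{proof}

For example, if $k=3\cdot2^a$ and $t=2^{a+1}+1$ with $a\ge1$, then $s=2^a$. So $b_{k,t}(n)$ has order $n^{3/k}$, where \eqref{eq:conjecture} predicts $n^{2/k}$. The case $(k,t)=(6,5)$ can be checked by hand. Let $m\ge8$ be divisible by $4$, and let the ground set consist of two copies of the edge set of $K_m$ and one extra point. For every $j$, let $F_{j,i}$ consist of the edges through $i$ in the first copy, the edges avoiding $i$ in the second copy, and the extra point. Any $1$, $2$, $3$, or $4$ of these $m$ sets have an odd intersection, and any $5$ or $6$ have an even one.

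\section{Concluding remarks} \label{sec:remark}

Theorem~\ref{thm:main} does not give the exact rank of the permanent in characteristic $2$, where it coincides with the determinant. Houston, Goucher, and Johnston~\cite{HGJ} proved the upper bound $2^n-n$ in that case. Together with our lower bound $2^{n-1}$, this determines the rank up to a factor of $2$.

\begin{problem}
Is $\rk\per_n=2^n-n$ over every field of characteristic $2$?
\end{problem}

The Splitting Lemma depends on which coordinates of a vector are exactly zero, so it gives no bound on border rank. Indeed, $W_d$ has rank $d$ and is a limit of tensors of rank $2$. The lemma also needs each linear form in \eqref{eq:decomposition} to involve a single row of the matrix. For $n=3$, Glynn's formula stays optimal without this restriction~\cite{IT}.

\begin{problem}
Can the complex $n\times n$ permanent be written as a sum of fewer than $2^{n-1}$ products of $n$ arbitrary linear forms in the entries?
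\end{problem}

Finally, Theorem~\ref{thm:more}(b) covers rectangular permanents with an odd number of rows. For an even number of rows, the bounds of~\cite{Lee} leave a gap already for the Waring rank.

\begin{problem}
Determine $\rk\per_{k,m}$ over $\CC$ when $k$ is even and $4\le k<m$.
\end{problem}

\begin{thebibliography}{99}
\small

\bibitem{BF} L.~Babai and P.~Frankl. \emph{Linear Algebra Methods in Combinatorics}. University of Chicago, 1992.

\bibitem{BBCG} E.~Ballico, A.~Bernardi, M.~Christandl, and F.~Gesmundo. On the partially symmetric rank of tensor products of $W$-states and other symmetric tensors. \emph{Rend. Lincei Mat. Appl.}, 30:93--124, 2019.

\bibitem{BBT} W.~Buczy\'nska, J.~Buczy\'nski, and Z.~Teitler. Waring decompositions of monomials. \emph{J. Algebra}, 378:45--57, 2013.

\bibitem{CCS} S.~Canino, A.~Casarotti, and P.~Santarsiero. A new bound on the rank of tensor product of $W$-states. Preprint, 2025.

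\bibitem{CCCGW} E.~Carlini, M.~V. Catalisano, L.~Chiantini, A.~V. Geramita, and Y.~Woo. Symmetric tensors: rank, Strassen's conjecture and $e$-computability. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.}, 18:363--390, 2018.

\bibitem{CCG} E.~Carlini, M.~V. Catalisano, and A.~V. Geramita. The solution to the Waring problem for monomials and the sum of coprime monomials. \emph{J. Algebra}, 370:5--14, 2012.

\bibitem{CCDJW} L.~Chen, E.~Chitambar, R.~Duan, Z.~Ji, and A.~Winter. Tensor rank and stochastic entanglement catalysis for multipartite pure states. \emph{Phys. Rev. Lett.}, 105:200501, 2010.

\bibitem{CF} L.~Chen and S.~Friedland. The tensor rank of tensor product of two three-qubit $W$ states is eight. \emph{Linear Algebra Appl.}, 543:1--16, 2018.

\bibitem{CJZ} M.~Christandl, A.~K. Jensen, and J.~Zuiddam. Tensor rank is not multiplicative under the tensor product. \emph{Linear Algebra Appl.}, 543:125--139, 2018.

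\bibitem{CGLM} P.~Comon, G.~Golub, L.-H. Lim, and B.~Mourrain. Symmetric tensors and symmetric tensor rank. \emph{SIAM J. Matrix Anal. Appl.}, 30:1254--1279, 2008.

\bibitem{Derksen} H.~Derksen. On the nuclear norm and the singular value decomposition of tensors. \emph{Found. Comput. Math.}, 16:779--811, 2016.

\bibitem{DT} H.~Derksen and Z.~Teitler. Lower bound for ranks of invariant forms. \emph{J. Pure Appl. Algebra}, 219:5429--5441, 2015.

\bibitem{DOW} Z.~Dong, M.~Ouyang, and L.~Wei. Sharp bounds on $k$-wise generalizations of oddtowns and eventowns. arXiv:2606.11139, 2026.

\bibitem{GOV} F.~Gesmundo, A.~Oneto, and E.~Ventura. Partially symmetric variants of Comon's problem via simultaneous rank. \emph{SIAM J. Matrix Anal. Appl.}, 40:1453--1477, 2019.

\bibitem{Glynn} D.~G. Glynn. The permanent of a square matrix. \emph{European J. Combin.}, 31:1887--1891, 2010.

\bibitem{Gottlieb} D.~H. Gottlieb. A certain class of incidence matrices. \emph{Proc. Amer. Math. Soc.}, 17:1233--1237, 1966.

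\bibitem{HJK} J.~I. Han, J.-H. Ju, and Y.~Kim. Recursive Koszul flattenings of determinant and permanent tensors. Preprint, 2025.

\bibitem{HGJ} R.~Houston, A.~P. Goucher, and N.~Johnston. A new formula for the determinant and bounds on its tensor and Waring ranks. \emph{Combin. Probab. Comput.}, 33:769--794, 2024.

\bibitem{IT} N.~Ilten and Z.~Teitler. Product ranks of the $3\times3$ determinant and permanent. \emph{Canad. Math. Bull.}, 59:311--319, 2016.

\bibitem{Lee} H.~Lee. Power sum decompositions of elementary symmetric polynomials. \emph{Linear Algebra Appl.}, 492:89--97, 2016.

\bibitem{Li} J.~Li. The Comon rank gap of a third-order symmetric tensor can exceed one. arXiv:2610.01660, 2026.

\bibitem{OV} J.~O'Neill and J.~Verstra\"ete. A note on $k$-wise oddtown problems. \emph{Graphs Combin.}, 38:101, 2022.

\bibitem{RS} K.~Ranestad and F.-O. Schreyer. On the rank of a symmetric form. \emph{J. Algebra}, 346:340--342, 2011.

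\bibitem{Ryser} H.~J. Ryser. \emph{Combinatorial Mathematics}. Mathematical Association of America, 1963.

\bibitem{Shitov} Y.~Shitov. A counterexample to Comon's conjecture. \emph{SIAM J. Appl. Algebra Geom.}, 2:428--443, 2018.

\end{thebibliography}

\end{document}
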